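\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Small Cochains and Topological Overlap\\ for Ramanujan Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaufman, Kazhdan and Lubotzky proved that the $2$-skeletons of $3$-dimensional Ramanujan complexes over a large residue field are topological expanders of bounded degree. We give a short, self-contained proof. A continuity argument in the target plane reduces the problem to an isoperimetric inequality for \emph{small $1$-cochains}, and this inequality follows from two applications of a spectral gap. The proof needs no expansion of $2$-cochains, no cofilling inequality for them, no coboundary expansion of spherical buildings and no general position.

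We obtain the overlap constant $1/60$ whenever the residue field has at least $100$ elements. Since the third dimension plays no role, the proof also covers the $2$-dimensional Ramanujan complexes themselves, which were Gromov's original candidates.
\end{abstract}

\section{Introduction}

Among the triangles spanned by $n$ points of the plane, a fixed fraction always have a point in common. This is a theorem of Boros and F\"uredi~\cite{BF}, and B\'ar\'any~\cite{Barany} proved its analogue in every dimension. Gromov~\cite{Gromov} discovered that it remains true when the triangles are bent arbitrarily, and asked which complexes other than the complete one behave in this way.

\begin{definition}
A finite pure $2$-dimensional simplicial complex $Y$ has the \emph{$c$-topological overlapping property} if, for every continuous $f:Y\to\R^2$, some point lies in the images of at least a $c$-fraction of the triangles of $Y$. Complexes that have this property with a common $c>0$ form a family of \emph{topological expanders}.
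\end{definition}

In Gromov's examples the number of triangles at a vertex is unbounded. As candidates of bounded degree he proposed the $2$-dimensional Ramanujan complexes, which are finite quotients of the Bruhat--Tits building $\tilde A_2(F)$ of a local field $F$. Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP} settled the case of affine maps. The first topological expanders of bounded degree were found by Kaufman, Kazhdan and Lubotzky~\cite[Theorem 1.3]{KKL}: for large $q$, they are the $2$-skeletons of the non-partite Ramanujan quotients of $\tilde A_3(\F_q((t)))$ constructed in~\cite{LSV2}. We prove their theorem in the following stronger form. (Finite quotients are understood as in~\cite{KKL}; see Section~\ref{sec:affine}.)

\begin{thm}\label{thm:main}
Let $F$ be a non-archimedean local field with residue field $\F_q$, where $q\ge100$. Let $X$ be a finite quotient of $\tilde A_3(F)$ or of $\tilde A_2(F)$. Then the $2$-skeleton of $X$ has the $\frac1{60}$-topological overlapping property, and each of its vertices lies in $O(q^5)$ triangles.

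In particular, for fixed $q\geq 100$, the $2$-skeletons of the $3$-dimensional non-partite Ramanujan complexes of~\cite{LSV2} form an infinite family of topological expanders of bounded degree.
\end{thm}

To describe the method we need some notation. Let $Y$ be a finite pure $2$-dimensional complex, and let $(u,v,w)$ be a uniformly random ordered triangle of $Y$. We identify a cochain $\alpha\in C^i=C^i(Y,\F_2)$ with a subset of the set $Y(i)$ of $i$-faces. Its norm $\|\alpha\|$ is the probability that it contains $u$, $uv$ or $uvw$, for $i=0,1,2$ respectively. Its coboundary $\delta\alpha$ consists of the $(i+1)$-faces containing an odd number of members of $\alpha$. We write $\one\in C^0$ for the set of all vertices. A cochain $\alpha\in C^1$ is \emph{minimal} if $\|\alpha\|\le\|\alpha+\delta\gamma\|$ for all $\gamma\in C^0$.

The proof in~\cite{KKL} applies a criterion of Gromov, in the form established by Dotterrer, Kaufman and Wagner~\cite{DKW}. The demanding hypothesis of this criterion is a \emph{cofilling inequality}: every small $2$-coboundary must be the coboundary of a small $1$-cochain. To verify it, one proves an isoperimetric inequality for $2$-cochains in the ambient $3$-dimensional complex, using the coboundary expansion of the spherical building of $\F_q^4$, and then runs a local correction procedure. Oppenheim~\cite{Opp15}, Evra and Kaufman~\cite{EK}, and Kaufman and Mass~\cite{KM22,KM25} generalized and streamlined this argument. The simplest version we know is the spectral one of Dikstein and Dinur~\cite{DD}. All of these routes to overlap pass through the cofilling inequality, and need the extra dimension and the coboundary expansion of its links.

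Our main observation is that the cofilling inequality can be dropped.

\begin{thm}\label{thm:criterion}
Let $Y$ be a finite pure $2$-dimensional complex, and let $K_0,K_1,\eta>0$. Assume:
\begin{enumerate}[(i)]
\item every $\gamma\in C^0$ satisfies $\min(\|\gamma\|,\|\gamma+\one\|)\le K_0\|\delta\gamma\|$;
\item every minimal $\alpha\in C^1$ with $\|\alpha\|\le\eta$ satisfies $\|\alpha\|\le K_1\|\delta\alpha\|$.
\end{enumerate}
Then $Y$ has the $c$-topological overlapping property with
\[
c=\min\Big\{\frac{\eta}{K_1+1},\ \frac1{1+4K_0(2K_1+1)}\Big\}.
\]
\end{thm}

The reason is as follows. Gromov's argument has to fill only one coboundary for each point $p$ of the plane, namely the set of triangles whose boundary winds an odd number of times around $p$. This set comes with a natural filling, defined up to coboundaries: the edges that cross a ray from $p$ an odd number of times. The norm of its minimal representative is zero when $p$ is far away, and changes slowly as $p$ moves. If no point is heavily covered, then (ii) excludes a whole interval of values for this norm. So the norm never becomes large.

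Apart from this step, we follow Gromov's scheme as presented in~\cite{DKW} and, for the plane, by Yehudayoff~\cite{Yeh}. We express the mod $2$ intersection numbers through square roots, which lets us work directly with an arbitrary continuous map.

Condition (i) is ordinary graph expansion. Condition (ii) follows from the next inequality, in which a $\lambda$-expander is a graph whose random walk has second eigenvalue at most $\lambda$.

\begin{thm}\label{thm:iso}
Let $Y$ be a finite pure $2$-dimensional complex whose $1$-skeleton and vertex links are $\lambda$-expanders. Then every minimal $\alpha\in C^1$ satisfies
\[
\|\delta\alpha\|\ \ge\ 6\|\alpha\|\Big(\frac14-\lambda-\|\alpha\|\Big).
\]
\end{thm}

Inequalities of this kind are known. The one closest to ours is the preliminary, two-dimensional case treated in~\cite[Theorem 1.9]{KKL}, which has the same threshold $\frac14$; see also~\cite{LM,Opp15}. Our proof takes a few lines. It starts from the triangle count used in~\cite{KKL} and, as in~\cite{DD}, uses a second moment instead of dividing the vertices into thin and thick ones. The inequality for $2$-cochains in~\cite{KKL} has other applications; we bypass it and do not reprove it.

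Finally, a somewhat longer substitute for Theorem~\ref{thm:iso} gives the best possible spectral condition. This is not needed for Theorem~\ref{thm:main}.

\begin{thm}\label{thm:sharp}
Let $0<\kappa\le\frac12$. A connected finite pure $2$-dimensional complex whose vertex links are $(\frac12-\kappa)$-expanders has the $\frac{\kappa^3}{41}$-topological overlapping property. In particular, the finite quotients of $\tilde A_2(F)$ are topological expanders for every non-archimedean local field $F$.
\end{thm}

This confirms Gromov's proposal, which was left open in~\cite{KKL}; we know of no earlier proof. Gromov had treated maps of bounded multiplicity on each face. A related result is the waist inequality in codimension two that Bader and Sauer~\cite{BS} deduce from property (T), by means of a cofilling inequality with integer coefficients.

Sections~\ref{sec:prelim} and~\ref{sec:buildings} collect, with proofs, the standard eigenvalue bounds that we use. Section~\ref{sec:overlap} proves Theorem~\ref{thm:criterion} and deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:iso}, which is proved in Section~\ref{sec:iso}. Section~\ref{sec:sharp} contains the proof of Theorem~\ref{thm:sharp}.

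\section{Expansion of graphs and links}\label{sec:prelim}

\subsection{Graphs}
Our graphs are finite and come with a random oriented edge $(u,v)$, whose law is symmetric and gives positive probability to every vertex and edge. For a real function $h$ on the vertices, $\E h$ means $\E h(u)$. The operator $Ah(x)=\E[h(v)\mid u=x]$ is self-adjoint for the inner product $\E[gh]$. For $0\le\lambda<1$, the graph is a \emph{$\lambda$-expander} if all eigenvalues of $A$ on functions of mean zero are at most $\lambda$. Equivalently,
\begin{equation}\label{eq:gap}
\E[h(u)h(v)]\le\lambda\,\E h^2+(1-\lambda)(\E h)^2\qquad\text{for all }h.
\end{equation}
Taking for $h$ the indicator of a set $\gamma$ of probability $m$ gives
\begin{equation}\label{eq:cheeger}
\Pr[\text{exactly one of $u,v$ lies in }\gamma]\ \ge\ 2(1-\lambda)m(1-m)\ \ge\ (1-\lambda)\min(m,1-m).
\end{equation}

\subsection{From links to the skeleton}
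Let $Y$ be a finite pure $2$-dimensional complex with random ordered triangle $(u,v,w)$. We give the $1$-skeleton the law of $(u,v)$. We give the link of a vertex $x$ the law of $(v,w)$ conditioned on $u=x$, which is uniform on the oriented edges of the link. The following lemma is due to Oppenheim~\cite{Opp18}.

\begin{lemma}\label{lem:descent}
If $Y$ is connected and its vertex links are $\lambda$-expanders, with $\lambda<\frac12$, then its $1$-skeleton is a $\frac{\lambda}{1-\lambda}$-expander.
\end{lemma}

\begin{proof}
Let $Ah=\mu h$ with $\E h=0$ and $\E h^2=1$. By connectivity, $\mu<1$. Apply~\eqref{eq:gap} in the link of $u$ and average over $u$:
\[
\mu=\E[h(v)h(w)]\le\lambda+(1-\lambda)\E(Ah)^2=\lambda+(1-\lambda)\mu^2.
\]
This says that $(1-\mu)(\lambda-(1-\lambda)\mu)\ge0$.
\end{proof}

\section{Buildings and their quotients}\label{sec:buildings}

\subsection{Spherical buildings}\label{sec:spherical}
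Let $S(r,q)$ be the complex of flags of non-zero proper subspaces of $\F_q^r$.

The graph $S(3,q)$ joins the points of a projective plane to the lines through them. Its incidence matrix $N$ satisfies $NN^t=qI+J$, where $J$ is the all-ones matrix. So its adjacency eigenvalues are $\pm(q+1)$, once each, and $\pm\sqrt q$. Thus $S(3,q)$ is a $\frac{\sqrt q}{q+1}$-expander, and in particular a $\frac1{10}$-expander when $q\ge100$.

The complex $S(4,q)$ is connected and $2$-dimensional. The link of a subspace of dimension $1$ or $3$ is $S(3,q)$. The link of a subspace of dimension $2$ is a complete bipartite graph, which is a $0$-expander. Every edge lies in $q+1$ triangles, so the random edge is uniform. By Lemma~\ref{lem:descent}, for $q\ge100$ the $1$-skeleton of $S(4,q)$, with the uniform law on its edges, is a $\frac19$-expander.

\subsection{Quotients of Bruhat--Tits buildings}\label{sec:affine}
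Let $F$ have residue field $\F_q$. The building $\tilde A_d(F)$ of $PGL_{d+1}(F)$ is a connected $d$-dimensional complex with all vertex links isomorphic to $S(d+1,q)$; see~\cite{LSV1}. By a \emph{finite quotient} we mean $X=\Gamma\backslash\tilde A_d(F)$, where $\Gamma$ is a cocompact lattice whose non-trivial elements move every vertex to distance more than $2$. This is the convention of~\cite{KKL}. It ensures that $X$ is a simplicial complex with the same links as the building. Ramanujan complexes are particular finite quotients, and arbitrarily large non-partite ones are constructed in~\cite{LSV2} for $F=\F_q((t))$. We use nothing about $X$ except its connectivity and its links.

\begin{proposition}\label{prop:quotients}
Let $q\ge100$ and $d\in\{2,3\}$, and let $Y$ be the $2$-skeleton of a finite quotient of $\tilde A_d(F)$. Then the vertex links and the $1$-skeleton of $Y$ are $\frac18$-expanders.
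\end{proposition}

\begin{proof}
Each link of $Y$ is the $1$-skeleton of $S(d+1,q)$, with the uniform law on its edges, so it is a $\frac19$-expander. Apply Lemma~\ref{lem:descent}.
\end{proof}

\section{From small cochains to topological overlap}\label{sec:overlap}

Let $Y$ and $c$ be as in Theorem~\ref{thm:criterion}, and identify $\R^2$ with $\C$. Suppose, for a contradiction, that $f:Y\to\C$ is continuous and that every point lies in the images of less than a $c$-fraction of the triangles.

\subsection{Cochains attached to a grid}
Let $Q$ be a closed square containing $f(Y)$ in its interior. The images of the triangles are compact, so every point has a neighbourhood that meets only the images containing that point. By the Lebesgue number lemma, we can cut $Q$ into a grid of small closed squares $R$, each meeting the images of less than a $c$-fraction of the triangles. The random vertex and the random edge lie in the random triangle. Hence, for every $R$,
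\begin{equation}\label{eq:light}
\big\|\{\tau\in Y(i): f(\tau)\cap R\ne\emptyset\}\big\|<c\qquad(i=0,1,2).
\end{equation}

\begin{lemma}\label{lem:grid}
There are cochains $\beta_p\in C^1$, indexed by the vertices $p$ of the grid, and $\gamma_\ell\in C^0$, indexed by its edges $\ell$, such that:
\begin{enumerate}[(a)]
\item $\|\delta\beta_p\|<c$ for every $p$;
\item $\|\beta_p+\beta_{p'}+\delta\gamma_\ell\|<c$ for every $\ell=pp'$, and this cochain is zero if $\ell\subset\partial Q$;
\item $\|\sum_{\ell\subset\partial R}\gamma_\ell\|<c$ for every small square $R$;
\item $\sum_{\ell\subset\partial Q}\gamma_\ell=\one$;
\item every $\beta_p$ is minimal, and $\beta_p=0$ for $p\in\partial Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the product cell complex $Y\times Q$ consider the function $\Phi(y,z)=f(y)-z$. Choose a square root of $\Phi$ at each vertex of $Y\times Q$. For an edge $\xi$ of $Y\times Q$, put $\omega(\xi)=1$ if $\Phi$ has no zero on $\xi$ and the root chosen at one end, continued along $\xi$, becomes the negative of the root chosen at the other end. In all other cases put $\omega(\xi)=0$.

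Along a closed edge path on which $\Phi$ has no zero, the sum of $\omega$ is the winding number of $\Phi$ about $0$, modulo $2$. In particular, $\omega$ sums to zero around every $2$-cell on which $\Phi$ has no zero. For an edge $e$ and a vertex $x$ of $Y$, define
\[
\beta_p(e)=\omega(e\times p),\qquad\gamma_\ell(x)=\omega(x\times\ell).
\]
The three kinds of $2$-cells, $t\times p$, $e\times\ell$ and $x\times R$, give respectively
\begin{align*}
\delta\beta_p(t)&=0&&\text{unless }p\in f(t),\\
(\beta_p+\beta_{p'}+\delta\gamma_\ell)(e)&=0&&\text{unless $f(e)$ meets }\ell=pp',\\
\textstyle\sum_{\ell\subset\partial R}\gamma_\ell(x)&=0&&\text{unless }f(x)\in R.
\end{align*}
Together with~\eqref{eq:light} and $f(Y)\cap\partial Q=\emptyset$, this proves (a), (b) and (c). Part (d) holds because $f(x)-z$ winds once around $0$ as $z$ goes around $\partial Q$.

If $p\in\partial Q$, then $f-p$ takes its values in an open half-plane not containing $0$, so it has a continuous square root on all of $Y$. In this case $\beta_p$ is a coboundary, namely that of the set of vertices at which this root differs from the chosen one.

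To obtain (e), choose for each $p$ a cochain $g_p\in C^0$ minimizing $\|\beta_p+\delta g_p\|$. Replace $\beta_p$ by $\beta_p+\delta g_p$, and $\gamma_{pp'}$ by $\gamma_{pp'}+g_p+g_{p'}$. None of the cochains in (a)--(d) changes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

\emph{Step 1: $\|\beta_p\|\le K_1c$ for all $p$.} This holds on $\partial Q$ by (e). Suppose that it holds at $p$, and let $\ell=pp'$ be an edge of the grid. By minimality and (b),
\[
\|\beta_{p'}\|\le\|\beta_{p'}+\delta\gamma_\ell\|\le\|\beta_p\|+c\le(K_1+1)c\le\eta.
\]
So (ii) applies to $\beta_{p'}$, and with (a) it improves the bound to $\|\beta_{p'}\|\le K_1c$. Since the grid is connected, the claim follows.

\medskip\noindent
\emph{Step 2: each $\gamma_\ell$ is almost constant.} By Step 1 and (b), $\|\delta\gamma_\ell\|\le(2K_1+1)c$. By (i), there is $\epsilon_\ell\in\F_2$ with
\[
\|\gamma_\ell+\epsilon_\ell\one\|\le K_0\|\delta\gamma_\ell\|\le K_0(2K_1+1)c.
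\]
If $\ell\subset\partial Q$, then $\delta\gamma_\ell=0$ by (b) and (e), so $\gamma_\ell=\epsilon_\ell\one$.

\medskip\noindent
\emph{Step 3: parity.} By (d), $\sum_{\ell\subset\partial Q}\epsilon_\ell=1$. Every interior edge of the grid lies in two small squares, so some small square $R$ has $\sum_{\ell\subset\partial R}\epsilon_\ell=1$. By (c) and Step 2,
\[
1=\|\one\|\le\Big\|\sum_{\ell\subset\partial R}\gamma_\ell\Big\|+\sum_{\ell\subset\partial R}\|\gamma_\ell+\epsilon_\ell\one\|<c+4K_0(2K_1+1)c\le1.
\]
This contradiction proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let $Y$ be the $2$-skeleton of $X$. By Proposition~\ref{prop:quotients} we may take $\lambda=\frac18$. Then~\eqref{eq:cheeger} gives (i) with $K_0=\frac87$. Theorem~\ref{thm:iso} gives (ii) with $\eta=\frac1{15}$ and $K_1=3$, because $6(\frac14-\frac18-\frac1{15})=\frac7{20}>\frac13$. Theorem~\ref{thm:criterion} now yields $c=\min\{\frac1{60},\frac1{33}\}=\frac1{60}$.

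The triangles at a vertex of $Y$ correspond to the edges of $S(4,q)$ or of $S(3,q)$, so there are at most $3(q^3+q^2+q+1)(q^2+q+1)$ of them.\qed

\section{Expansion of small $1$-cochains}\label{sec:iso}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Regard $\alpha$ as a real function with values $0$ and $1$, and put
\[
a(x)=\Pr[uv\in\alpha\mid u=x],\qquad m=\E a=\|\alpha\|,\qquad M=\E a^2.
\]
Adding $\delta\{x\}$ to $\alpha$ flips exactly the edges at $x$. So minimality implies $a(x)\le\frac12$ for all $x$.

We first use the links. If a triangle has $k\in\{0,1,2,3\}$ edges in $\alpha$, then the indicator that $k$ is odd is at least $k-2\binom k2$. Average this over the triangles, and then apply~\eqref{eq:gap} in the link of $u$ to the function $v\mapsto\alpha(uv)$:
\begin{equation}\label{eq:local}
\|\delta\alpha\|\ \ge\ 3m-6\,\E[\alpha(uv)\alpha(uw)]\ \ge\ 3m-6\lambda m-6(1-\lambda)M.
\end{equation}

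Next we use the $1$-skeleton. Since $(1-2a(u))(1-2a(v))\ge0$, we have $a(u)+a(v)\le\frac12+2a(u)a(v)$. Multiply by $\alpha(uv)$, average, and apply~\eqref{eq:gap} to $a$:
\[
2M=\E\big[\alpha(uv)(a(u)+a(v))\big]\le\frac m2+2\,\E[a(u)a(v)]\le\frac m2+2\lambda M+2m^2.
\]
Thus $(1-\lambda)M\le\frac m4+m^2$. Substituting in~\eqref{eq:local} gives $\|\delta\alpha\|\ge6m(\frac14-\lambda-m)$.
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\section{The sharp spectral threshold}\label{sec:sharp}

Let $Y$ be connected, with vertex links that are $\lambda$-expanders for $\lambda=\frac12-\kappa$. This is the hypothesis of the spectral criterion for property (T) of \.Zuk~\cite{Zuk} and of Ballmann and \'Swi\k{a}tkowski~\cite{BSw}. By Lemma~\ref{lem:descent}, the $1$-skeleton is a $(1-2\kappa)$-expander. We verify (ii) by applying Garland's method~\cite{Garland}, which underlies that criterion, to a signed Laplacian.

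\begin{proposition}\label{prop:sharp}
Every minimal $\alpha\in C^1$ with $\|\alpha\|\le\kappa/4$ satisfies $\|\alpha\|\le10\kappa^{-2}\|\delta\alpha\|$.
\end{proposition}

\begin{proof}
Put $\sigma=(-1)^\alpha$. For a real function $h$ on the vertices, let
\[
\Delta h(x)=h(x)-\E[\sigma(uv)h(v)\mid u=x],\qquad
\cE(h)=\E[h\,\Delta h]=\tfrac12\E\big(h(u)-\sigma(uv)h(v)\big)^2.
\]
Choose $h:Y(0)\to[-1,1]$ minimizing $\cE(h)-\kappa\,\E h^2$, and write $\cE=\cE(h)$. The constant function $1$ gives the value $2\|\alpha\|-\kappa\le-\kappa/2$, so $\E h^2\ge\frac12$.

Vary $h$ at a single vertex. Where $|h|<1$, we get $\Delta h=\kappa h$. Where $|h|=1$, we get $h\Delta h\le\kappa$, and there $h\Delta h\ge0$ by the definition of $\Delta$. In both cases $(\Delta h)^2\le\kappa\,h\Delta h$. Hence $\E(\Delta h)^2\le\kappa\cE$.

Apply~\eqref{eq:gap} in the link of $u$ to the function $v\mapsto\sigma(uv)h(v)$, whose mean is $h(u)-\Delta h(u)$. We have $\sigma(uv)\sigma(uw)=\sigma(vw)$ unless $uvw\in\delta\alpha$. Since $|h|\le1$, averaging over $u$ gives
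\[
\E h^2-\cE-2\|\delta\alpha\|\le\lambda\,\E h^2+(1-\lambda)\,\E(h-\Delta h)^2.
\]
Expanding the square, we obtain $2\kappa\cE\le\E(\Delta h)^2+2\|\delta\alpha\|$. Therefore
\begin{equation}\label{eq:energy}
\cE\le2\kappa^{-1}\|\delta\alpha\|.
\end{equation}

It remains to bound $\|\alpha\|$ in terms of $\cE$. Let $g=|h|$ and $\alpha'=\alpha+\delta\{x:h(x)<0\}$. The quantity $|h(u)-\sigma(uv)h(v)|$ equals $g(u)+g(v)$ if $uv\in\alpha'$, and equals $|g(u)-g(v)|$ otherwise. From this, and from~\eqref{eq:gap} for the $1$-skeleton,
\[
\E[\alpha'(uv)g(u)^2]\le\cE,\qquad 2\kappa\Var g\le\tfrac12\E(g(u)-g(v))^2\le\cE.
\]
For every value of $u$ we have
\[
\tfrac12\le\E h^2=(\E g)^2+\Var g\le2g(u)^2+2(g(u)-\E g)^2+\Var g.
\]
Multiplying by $\alpha'(uv)$ and averaging gives $\frac12\|\alpha'\|\le2\cE+3\Var g\le\frac5{2\kappa}\cE$, as $\kappa\le\frac12$. By minimality $\|\alpha\|\le\|\alpha'\|$, and~\eqref{eq:energy} finishes the proof.
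\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By~\eqref{eq:cheeger} and Proposition~\ref{prop:sharp}, Theorem~\ref{thm:criterion} applies with $K_0=\frac1{2\kappa}$, $K_1=10\kappa^{-2}$ and $\eta=\frac\kappa4$. It gives
\[
c=\min\Big\{\frac{\kappa^3}{40+4\kappa^2},\ \frac{\kappa^3}{40+2\kappa^2+\kappa^3}\Big\}\ge\frac{\kappa^3}{41}.
\]
The links of a finite quotient of $\tilde A_2(F)$ are $\frac{\sqrt q}{q+1}$-expanders by Section~\ref{sec:spherical}, and $\frac{\sqrt q}{q+1}\le\frac{\sqrt2}3<\frac12$ for every $q\ge2$.
\end{proof}

\begin{remark}
The threshold $\frac12$ cannot be raised. The standard triangulation of the torus $(\R/2\pi\mathbb{Z})^2$ by $2n^2$ triangles has hexagonal links, which are $\frac12$-expanders. Under $(x,y)\mapsto(\cos x,\cos y)$ every point has at most four preimages, so it lies in the images of at most $24$ triangles.
\end{remark}

\end{document}
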